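\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newtheorem{theorem}{\indent Theorem}[section]
\newtheorem{lemma}[theorem]{\indent Lemma}
\newtheorem{remarks}[theorem]{\indent Remarks}
\newtheorem{proposition}[theorem]{\indent Proposition}
\newtheorem{corollary}[theorem]{\indent Corollary}
\newenvironment{definition}{\par\smallskip{\bf Definition.}~}{\par\smallskip}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\GA}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\dH}{\partial\mathbb{H}}
\newcommand{\dg}{^\circ}

\begin{document}

\title{Exceptional endpoints of the Weyl chamber flow\\ on irreducible quotients of $\PSL(2,\RR)\times\PSL(2,\RR)$}
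\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract: }For every irreducible lattice of $\PSL(2,\RR)\times\PSL(2,\RR)$, a semi-orbit of the Weyl chamber flow is dense as soon as one of its two endpoints avoids a set of packing dimension zero. For non-uniform lattices, this fails for every closed convex cone strictly inside the chamber. We compute the dimension of the exceptional set for a family of such cones. For infinitely many Hilbert modular lattices, we also construct a continuum of compact minimal sets which are not orbits.

\section{Introduction}

Let $\GA$ be an irreducible lattice of $G=\PSL(2,\RR)\times\PSL(2,\RR)$ and let $X=\GA\backslash G$. Put $\phi^\sigma=\pm\,\mathrm{diag}(e^{\sigma/2},e^{-\sigma/2})$ and $a(\sigma,\tau)=(\phi^\sigma,\phi^\tau)$. These elements form the diagonal group $A$, and those with $\sigma,\tau\geq0$ form the chamber $A^+$. An element $g=(g_1,g_2)$ of $G$ has two {\it endpoints} $g_1(\infty)$ and $g_2(\infty)$, which define a point of the Furstenberg boundary $\dH\times\dH$.

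In this setting, a conjecture of Margulis \cite{Margulis} predicted that all $A$-orbits are closed or dense. Ferte \cite[Theorem 1.2]{Ferte} showed that density can be read on the endpoints: $\GA gA^+$ is dense if one of them is fixed by a mixed element of $\GA$, or if exactly one is fixed by a given hyper-regular hyperbolic element. This applies to countably many values of the fixed endpoint.

Lindenstrauss \cite{Lindenstrauss} classified the invariant measures of positive entropy. By the method of \cite{EKL,EK}, it follows that the endpoints of {\it bounded} non-dense semi-orbits form a set of dimension zero. This settles the size of the exceptional set for uniform lattices, but does not control semi-orbits which spend their time in the cusps. For non-uniform lattices, Tomanov \cite{Tomanov} found countably many unbounded orbits which are neither closed nor dense. Bounded orbits with non-homogeneous closure were recently found by Wang and Wei \cite{WW} in quotients of symplectic groups.

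Our first result needs no boundedness assumption.

\begin{theorem}\label{density} Let $\GA$ be any irreducible lattice of $G$. There are subsets $E_1,E_2$ of $\dH$, of packing dimension zero (hence of Hausdorff dimension zero), such that $\GA gA^+$ is dense in $X$ whenever $g_1(\infty)\notin E_1$ or $g_2(\infty)\notin E_2$.
\end{theorem}

When there are cusps, the whole chamber is needed. For $\ep\geq0$, put
$$A_\ep=\{a(\sigma,\tau):\tau\geq0,\ \sigma\geq\ep\tau\},\qquad E(\ep)=\{g_1(\infty):\GA gA_\ep\text{ is not dense in }X\}.$$
Thus $A_0=A^+$. Theorem \ref{density} is the case $\ep=0$ of the next statement, applied to each factor.

\begin{theorem}\label{cones} Let $\GA$ be an irreducible lattice of $G$.\\
\indent 1) If $\GA$ is uniform or $\ep=0$, then $E(\ep)$ has packing dimension $0$.\\
\indent 2) If $\GA$ is not uniform and $\ep>0$, then $E(\ep)$ has packing dimension $1/2$.\\
\indent 3) If $\GA$ is not uniform and $0\leq\ep\leq1$, then $E(\ep)$ has Hausdorff dimension
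$$d(\ep)=\frac{\sqrt{1+\ep}-1}{\sqrt{1+\ep}+1}.$$
\end{theorem}

Up to exchanging the factors, a closed convex cone strictly inside $A^+$ lies in some $A_\ep$ with $0<\ep\leq1$. Hence:

\begin{corollary} Let $\GA$ be non-uniform and let $C\subseteq A^+$ be a closed convex cone. The set of points $g(\infty,\infty)$ such that $\GA gC$ is not dense has Hausdorff dimension zero if and only if $C=A^+$.
\end{corollary}

One would like $E_1$ and $E_2$ to be countable, at least for bounded orbits. This is false.

\begin{theorem}\label{bounded} Let $\KK$ be a real quadratic field having a unit $t\neq\pm1$ such that
\begin{equation}\label{norm}1+t^2=x^2+3y^2\quad\text{for some }x,y\in\KK.\end{equation}
Let $\GA$ be commensurable with the Hilbert modular lattice of $\KK$. Then some compact subset of $X$ contains a continuum of distinct $A$-minimal sets which are not orbits. The hypothesis holds for $\QQ(\sqrt2)$, $\QQ(\sqrt3)$, $\QQ(\sqrt5)$, $\QQ(\sqrt6)$, and for $\QQ(\sqrt{3q})$ whenever $q\equiv5\pmod{24}$ is prime.
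\end{theorem}

\begin{remarks} 1) Unlike Ferte's criterion, theorem \ref{density} does not decide whether a given point is exceptional.\\
2) We do not determine the Hausdorff dimension of $E(\ep)$ for $\ep>1$. For non-uniform lattices it lies between $3-2\sqrt2$ and $1/2$. Nor do we know whether the conclusion of theorem \ref{bounded} holds for every real quadratic field.
\end{remarks}

Section 2 describes excursions into the cusps. Section 3 draws two consequences from Lindenstrauss' theorem. The idea of pushing a measure of positive entropy away from a horospherical torus comes from \cite{EFS,Shi}. The upper bounds of theorem \ref{cones} are proved in section 4 and the lower bounds in section 5, by an optimization of the kind met in \cite{BL}. Theorem \ref{bounded} is proved in section 6.

\section{Horoballs and excursions}

The density of $\GA gA_\ep$ depends only on the commensurability class of $\GA$. Indeed, suppose that this set is dense and that $\GA'$ has finite index in $\GA$. The closure of $\GA'gA_\ep$ then has positive measure and is stable under $a(1,0)$, so it is everything by Moore's ergodicity theorem. Our statements are also unaffected by conjugating $\GA$ in $\widetilde G=\PGL(2,\RR)\times\PGL(2,\RR)$.

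We recall the structure of the cusps (\cite{Shimizu}, \cite[\S3]{Ferte}). There is a locally finite $\GA$-invariant family of disjoint horoballs in $\HH\times\HH$, based at the parabolic points, with finitely many orbits and cocompact complement. In suitable {\it cusp coordinates}, such a horoball is $\{\im z_1\im z_2>1\}$. Its stabilizer contains the translations by a lattice $N$ of $\RR^2$, and a map
$$D(z_1,z_2)=(e^\ell z_1,e^{-\ell}z_2),\qquad \ell>0,\quad DN=N.$$
Define the {\it height} by $h(\GA g)=\log(\im z_1\im z_2)$ if $(z_1,z_2)=g(i,i)$ lies in a horoball, and by $h(\GA g)=0$ otherwise. This function is proper, and $1$-Lipschitz in each of $z_1,z_2$.

Call $g$ {\it admissible} if $h(\GA g)=0$ and $g_1(\infty)$ is not the first coordinate of a parabolic point. An {\it excursion} of such a $g$ is a component $(s,s+2R)$ of the set of $\sigma>0$ with $h(\GA ga(\sigma,0))>0$. In the corresponding cusp coordinates, the value of $\log(\im z_1\im z_2)$ at $ga(\sigma,\tau)$ is
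\begin{equation}\label{cosh}
\log\frac{\cosh R}{\cosh(\sigma-s-R)}+\log\frac{\cosh\tau_0}{\cosh(\tau-\tau_0)}
\end{equation}
for some $\tau_0\in[-\infty,\infty]$. The last term means $\pm\tau$ if $\tau_0=\pm\infty$. Put $H=2\max(\tau_0,0)$. We call $(s,R,H)$ the {\it parameters} of the excursion.

\begin{lemma}\label{gap} If two excursions of $g$ have parameters $(s,R,H)$ and $(s',R',H')$ with $s<s'$, then
$$s'\geq s+2R+\min(H,H')-3.$$
\end{lemma}

\begin{proof} Let $y$ be a real number with $0\leq 2y\leq\min(H,H')$. By \eqref{cosh}, the two horoballs cut the line $\tau=y$ in intervals centered at $s+R$ and $s'+R'$. Their half-lengths are at least $R+y-\log4$ and $R'+y-\log4$, and they are disjoint.
\end{proof}

\section{Entropy of non-dense orbits}

Let $U_i$ be the group of the matrices $u_r=\left(\begin{smallmatrix}1&0\\r&1\end{smallmatrix}\right)$ in the $i$-th factor. By irreducibility, it acts freely on $X$. A probability measure $\nu$ on $X$ has leafwise measures $\nu_x$ on $U_i\simeq\RR$, which transform equivariantly under $A$. We use the following standard facts \cite[\S\S6--7]{EL}.
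\begin{itemize}
\item For a measurable partition into bounded open pieces of $U_i$-orbits, the conditional measures are the normalized restrictions of the $\nu_x$.
\item The $\nu_x$ are almost all trivial if and only if some conull set meets each $U_i$-orbit at most once.
\item If $\nu$ is invariant and ergodic under some $c\in A$ with $c_i\neq1$, the $\nu_x$ are almost all trivial or almost all non-atomic.
\item If $\nu$ is invariant under $a(1,0)$, its entropy vanishes if and only if its leafwise measures along $U_1$ are trivial. The same holds for a hyperbolic automorphism of a $2$-torus and either eigendirection.
\end{itemize}

\begin{theorem}[Lindenstrauss {\cite[Theorems 1.1 and 2.1]{Lindenstrauss}}]\label{rigidity} An $A$-invariant ergodic probability measure on $X$ with positive entropy for $a(1,0)$ or $a(0,1)$ is the Haar measure.
\end{theorem}

\begin{lemma}\label{leaf} Let $Y\neq X$ be a closed set with $YA^+\subseteq Y$. Let $\nu$ be a probability measure on $Y$, invariant and ergodic under some $c\in A$ with $c_i\neq1$. Then the leafwise measures of $\nu$ along $U_i$ are trivial.
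\end{lemma}

\begin{proof} Take $i=1$ and suppose that they are non-atomic. For $\delta<1/10$, call a compact set $B$ {\it $\delta$-thin} if $B\cap Bu_r=\emptyset$ whenever $\delta\leq|r|\leq1$. Let $m(\delta)$ be the supremum of $(\nu a)(B)$ over all $a\in A$ and all $\delta$-thin $B$.

We claim that $m(\delta)\to0$ as $\delta\to0$. The set $B\{u_r:|r|<1/4\}$ is measurably partitioned into open pieces of orbits, each meeting $B$ in a set of diameter less than $\delta$. Hence, for every $\eta>0$,
$$(\nu a)(B)\leq\eta+(\nu a)\big\{x:(\nu a)_x([-\delta,\delta])>\eta\,(\nu a)_x((-\tfrac14,\tfrac14))\big\}.$$
The last term depends only on $a_1$ modulo the powers of $c_1$. By non-atomicity it tends to $0$ uniformly in $a$. The claim follows.

Next we exclude escape of mass. Let $B_R$ be the set of $x$ such that $h(x)\geq2$ and $h(xa(\sigma,0))$ increases for $0\leq\sigma\leq R$. In cusp coordinates, the second condition means that the bottom row $(p,q)$ of $g_1$ satisfies $|p/q|\leq e^{-R}$. Multiplication by $u_r$ adds $r$ to $p/q$. So, for large $R$, compact subsets of $B_R$ are $3e^{-R}$-thin.

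By \eqref{cosh}, up to any given time, a ray $xa(\sigma,0)$ spends at most twice as long in $\{h>R+2\}$ as in $B_R$, apart from a constant depending on $x$. Therefore, for every $\tau$, each weak limit as $S\to\infty$ of
$$\frac1S\int_0^S\nu a(\sigma,\tau)\,d\sigma$$
gives mass at least $1-2m(3e^{-R})$ to $\{h\leq R+2\}$. Let $\nu_1$ be such a limit for $\tau=0$. The family $\nu_1a(0,\tau)$ is then tight. A limit $\nu_2$ of its averages over $\tau\geq0$ is an $A$-invariant probability measure on $Y$.

A $\delta$-thin set has a $\delta$-thin neighborhood, so $\nu_2(B)\leq m(\delta)$ for every $\delta$-thin $B$. Thus compact sets meeting each $U_1$-orbit at most once are $\nu_2$-null, and $\nu_2$ has positive entropy. By theorem \ref{rigidity}, $Y$ carries the Haar measure, a contradiction.
\end{proof}

Fix $\ep\geq0$ and a non-empty open subset $V$ of $X$. Put
$$Y_0=\{x:xA_\ep\cap V=\emptyset\},\qquad Y=\bigcap_{m\geq0}Y_0\,a(m,0).$$
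This is a decreasing intersection of closed sets. The set $Y$ consists of the $x$ such that $xa(\sigma,\tau)\notin V$ for all $\sigma\in\RR$ and $\tau\geq0$. So lemma \ref{leaf} applies to it.

In cusp coordinates, define two maps from the torus $\RR^2/N$ to $X$ by
$$x^-(w)=\GA\big(n(w_1),n(w_2)\iota\big),\qquad x^+(w)=\GA\big(n(w_1)\iota,n(w_2)\iota\big),$$
where $n(r)z=z+r$ and $\iota z=-1/z$. Each consists of two vertical vectors, based at $w_1+i$ and $w_2+i$. Let $W^\pm$ be the compact set of $w$ such that $x^\pm(D^nw)\in Y$ for all $n\in\ZZ$.

\begin{proposition}\label{zero} The following maps have zero topological entropy:\\
\indent 1) the map $a(1,0)$ on the one-point compactification $Y_0\cup\{\infty\}$,\\
\indent 2) the map $D$ on $W^+$ and on $W^-$.
\end{proposition}

\begin{proof} We use the variational principle. An invariant probability measure on $Y_0$ is carried by $Y$, so 1) follows from lemma \ref{leaf}.

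For 2), note that $x^\pm(Dw)=x^\pm(w)c^\pm$, where both components of $c^\pm\in A$ are non-trivial. Moreover $x^\pm$ maps each line in the $w_2$-direction bijectively onto a $U_2$-orbit. By lemma \ref{leaf}, every ergodic measure on $W^\pm$ has a conull set meeting each such line at most once. So its entropy vanishes.
\end{proof}

\section{Dense orbits}

We prove here the upper bounds of theorem \ref{cones}. Fix a compact subset of $G$ projecting onto $\{h=0\}$. Let $\mathcal G$ be the set of its admissible elements $g$ such that $\GA g\in Y_0$. As $V$ runs over a countable basis, the $\GA$-translates of the sets $\{g_1(\infty):g\in\mathcal G\}$ cover $E(\ep)$ up to a countable set. It is therefore enough to study one of them.

The idea is to move from an excursion in the direction of increasing $\tau$, until the flat leaves the horoball. There it follows two orbits of $D$, whose difference records where the excursion ends. Wherever this happens inside the cone, proposition \ref{zero} leaves few possibilities.

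\begin{definition} Let $M$ be a large constant. For an excursion with parameters $(s,R,H)$, a number $j\in[0,R]$ is {\it hidden} if $H=\infty$ or
$$s+j\leq\ep(H+j)+M.$$
The excursion is {\it active} if some $j$ is hidden. Let $F$ be the largest hidden number, with $F=0$ if there is none. The times in $[s+2R-F,s+2R]$ are {\it free}. We write $\Phi_g(T)$ for the measure of the set of free times of $g$ in $[0,T]$.
\end{definition}

In the next lemma, each excursion is written in cusp coordinates, and moved by the stabilizer of the cusp so that $ga(s,0)$ lies in a fixed compact subset of $G$.

\begin{lemma}\label{local} For every $\eta>0$ there are $M$ and $C$ with the following property. Let $T,f\geq0$. Consider all the excursions of elements of $\mathcal G$ such that $2R\geq T$ and the free times in $[s,s+T]$ have measure at most $f$. Then the elements $ga(s+T,0)$ are covered by $Ce^{\eta T+f}$ unit balls of $G$.
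\end{lemma}

\begin{proof} If $T\leq R$, then $ga(s+T,0)$ is at bounded distance from $a(T,0)$. So assume $R<T$ and fix the integer parts of $R$ and $F$, which costs a factor $(T+1)^2$. Put
$$\xi^-=g_1(0),\qquad\xi^+=g_1(\infty),\qquad\zeta=g_2(\infty),\qquad\beta=\xi^+-\xi^-.$$
Then $\xi^-$ is bounded and $|\beta|\asymp e^R$. We claim that $\beta$ lies in one of $O(e^{\eta R/2})$ intervals of length $e^F$. This is clear if $R-F$ is bounded in terms of $M$. In particular we may assume that $H$ and $\zeta$ are finite.

Let $j=n\ell$, with $n\in\ZZ$ and $\lfloor F\rfloor+M\leq j\leq\lfloor R\rfloor-M$. Apply $D^{-n}$. The first geodesic now crosses the line $\im z=1$ upwards at time $s+j+O(1)$, and downwards later. The second crosses it downwards at the positive time $H+j+O(1)$. The tangent vectors at these crossings are within $O(e^{-M})$ of the vertical vectors above $e^{-j}\xi^-$, $e^{-j}\xi^+$ and $e^j\zeta$.

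Since $j$ is not hidden, both resulting pairs of times $(\sigma,\tau)$ satisfy $\sigma-\ep\tau\geq M-O(1)$. So the two points
$$x^\pm\big(D^{-n}(\xi^\pm,\zeta)\big)$$
are within $O(e^{-M})$ of $Y_0\,a(M-O(1),0)$. By compactness they are within $\delta(M)$ of $Y$, where $\delta(M)\to0$ as $M\to\infty$.

Fix $r>0$ such that $4r(1+e^\ell)$ is less than the length of every non-zero vector of $N$. By proposition \ref{zero}, for some $n_0$, each of $W^\pm$ is covered by at most $e^{\eta\ell n_0/4}$ open Bowen balls of length $n_0$ and radius $r$. By compactness, if $M$ and $m$ are large, these balls contain every $w$ such that $x^\pm(D^kw)$ is within $\delta(M)$ of $Y$ for all $|k|\leq m$.

Cut the range of $n$ into blocks of length $n_0$, and subtract the two orbits. The values of $\beta$ then fall into $O(e^{\eta R/2})$ classes with the following property: if $\beta,\beta'$ are in the same class, then $(e^{-n\ell}(\beta-\beta'),0)$ is within $4r$ of $N$ for all $n$ in the range. Splitting each class into boundedly many pieces, we may also assume that $e^{-n\ell}|\beta-\beta'|\leq4r$ for the largest $n$. By the choice of $r$, this inequality passes from $n$ to $n-1$. For the smallest $n$ it gives $|\beta-\beta'|=O(e^F)$, which proves the claim.

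Finally, the first basepoint of $ga(s+T,0)$ has imaginary part $\asymp e^{2R-T}$ and real part $\beta+O(e^{2R-T})$. The second basepoint is bounded. Each interval of length $e^F$ thus accounts for $O(1+e^{F-2R+T})=O(e^f)$ unit balls.
\end{proof}

\begin{proposition}\label{global} Let $\eta$ and $M$ be as above, and let $\theta\geq0$. For large $T$, the set
$$\{g_1(\infty):g\in\mathcal G,\ \Phi_g(T)\leq\theta T\}$$
is covered by $e^{(\theta+3\eta)T}$ arcs of length $O(e^{-T})$.
\end{proposition}

\begin{proof} It suffices to cover the elements $ga(T,0)$ by that many unit balls. Let $h_0$ be large, and let $r$ be small compared with $1$ and with the injectivity radius of $\{h\leq h_0+1\}$. By proposition \ref{zero}, $\mathcal G$ splits into $e^{o(T)}$ classes with the following property: at each time $\sigma\in[0,T]$, the trajectories in $X$ of two members of a class are $r$-close as soon as one of them has height at most $h_0$.

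Fix a class and a member $g^0$ of it. Let $I_1,\dots,I_k$ be those components of $\{\sigma\in[0,T]:h(\GA g^0a(\sigma,0))>1\}$ on which the height somewhere exceeds $h_0$. Then $k\leq T/(h_0-1)$. For any member $g$, the intervals $I_p$ lie in distinct excursions of $g$. By \eqref{cosh}, each of these excursions begins $O(1)$ before $I_p$. Let $f_p$ be its free time up to the end of $I_p$, rounded up to an integer. If $\Phi_g(T)\leq\theta T$, then $\sum f_p\leq\theta T+k$. There are at most $\prod(|I_p|+O(1))\leq C_1^ke^{\eta T}$ choices of $(f_p)$, and we fix one.

On each component of the complement of the $I_p$, the path $ga(\sigma,0)$ stays $r$-close to $\ga g^0a(\sigma,0)$, for a single $\ga\in\GA$. There are boundedly many choices of $\ga$ at time $0$. Given $\ga$ before $I_p$, lemma \ref{local} leaves $O(e^{\eta|I_p|+f_p})$ unit balls for the position at the end of $I_p$. If $I_p$ ends before $T$, the height of $g^0$ is $1$ there, so each ball allows boundedly many values of the next $\ga$.

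Altogether we need $e^{o(T)}C_2^ke^{(\theta+2\eta)T}$ balls, where $C_2$ does not depend on $h_0$. It remains to take $h_0$ large.
\end{proof}

\begin{lemma}\label{liminf} If $0<\ep\leq1$, then $\liminf_{T\to\infty}\Phi_g(T)/T\leq d(\ep)$ for every $g\in\mathcal G$.
\end{lemma}

\begin{proof} We may assume that there are infinitely many active excursions. Number them, and put $L_k=s_k+F_k$ and $\lambda=1+1/\ep$. By definition,
$$\ep H_k\geq s_k+(1-\ep)F_k-M.$$
The number $\ep H_{k+1}\geq s_{k+1}-M$ satisfies the same lower bound. Lemma \ref{gap} then gives
$$s_{k+1}\geq s_k+2F_k+\frac{s_k+(1-\ep)F_k}{\ep}-O(1)=\lambda L_k-O(1).$$
In particular $L_k$ grows at least exponentially. Put $\Sigma_k=L_1+\dots+L_k$. The free times of the excursion $k+1$ come after $L_{k+1}$, so
$$\Phi_g(L_{k+1})=\sum_{p\leq k}(L_p-s_p)\leq\Sigma_k-\lambda\Sigma_{k-1}+O(k).$$
Suppose that $0<\theta<1$ and that $\Phi_g(T)\geq\theta T$ for all large $T$. The ratios $r_k=\Sigma_{k+1}/\Sigma_k$ then satisfy
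$$\theta r_k+\lambda/r_{k-1}\leq1+\theta+o(1).$$
Hence $r=\limsup r_k$ is finite and $\theta r+\lambda/r\leq1+\theta$. It follows that $4\lambda\theta\leq(1+\theta)^2$, that is, $\theta\leq(\sqrt\lambda-\sqrt{\lambda-1})^2=d(\ep)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{cones}, upper bounds] By proposition \ref{global}, for each $T_0$, the endpoints of the $g\in\mathcal G$ with $\Phi_g(T)\leq\theta T$ for all $T\geq T_0$ form a set of upper box dimension at most $\theta+3\eta$.

If $\GA$ is uniform, then $\Phi_g=0$. If $\ep=0$, an active excursion has $s\leq M$ or $H=\infty$, and the latter occurs at most once by lemma \ref{gap}. So $\Phi_g$ is bounded. In both cases $\theta$ and $\eta$ may be taken arbitrarily small, which proves 1).

Free times lie in the second halves of excursions, so $\Phi_g(T)\leq T/2$ in all cases. This gives the upper bound in 2).

Let $0<\ep\leq1$ and $\theta>d(\ep)$. By lemma \ref{liminf}, each endpoint belongs to the set of proposition \ref{global} for infinitely many integers $T$. The Hausdorff dimension is therefore at most $\theta+3\eta$, which gives the upper bound in 3).
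\end{proof}

\section{Non-dense orbits of smaller cones}

\begin{proof}[Proof of theorem \ref{cones}, lower bounds] The sets $E(\ep)$ increase with $\ep$, so we may assume $0<\ep\leq1$. By Selberg's arithmeticity theorem (see \cite[\S2]{Ferte}) and section 2, we may take $\GA=\PSL(2,\OO)$, where $\OO$ is the ring of integers of a real quadratic field. A star denotes Galois conjugation.

\smallskip\noindent\underline{Step 1: the endpoints.} Let $\mu>\kappa>\lambda=1+1/\ep$. Put $R_k=(\mu-\kappa)\mu^{k-1}$ and
$$\mathcal B_k=\{b\in\OO:e^{R_k}\leq b\leq2e^{R_k},\ |b^*|\leq2^{-k}\}.$$
Multiplication by a unit makes this rectangle nearly square. Hence $\mathcal B_k$ has $\asymp2^{-k}e^{R_k}$ elements for $k\geq k_0$. Taking norms shows that two of them differ by at least $2^{k-1}\geq2$. Fix units $T_k>1$ with
$$2\log T_k=(\kappa-2)\mu^k+\kappa\mu^{k-1}+O(1).$$
Choose any $b_k\in\mathcal B_k$ for $k\geq k_0$. Define vectors of $\OO^2$ by $e_{k_0-1}=(0,1)$, $f_{k_0}=(1,0)$ and
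$$e_k=e_{k-1}+b_kf_k,\qquad f_{k+1}=f_k+T_ke_k.$$
They give the convergents of the continued fraction $\xi=[b_{k_0};T_{k_0},b_{k_0+1},T_{k_0+1},\dots]$. We have
$$s_k:=2\log\|f_k\|=\kappa\mu^{k-1}+O(k),\qquad q_k:=2\log\|e_k\|=2\mu^k-\kappa\mu^{k-1}+O(k).$$
The series $\sum(|b_k^*|+|T_k^*|)$ converges. So $e_k^*$ and $f_k^*$ are bounded, and $f_k^*=f_\infty+O(1/T_k)$ for some non-zero vector $f_\infty$. Choose $g$ such that $g_1(\infty)=\xi$ and $g_2(\infty)$ is the line spanned by $f_\infty$.

\smallskip\noindent\underline{Step 2: $\GA gA_\ep$ is not dense.} If $w$ belongs to a basis of $\OO^2$, then
$$h(\GA ga(\sigma,\tau))\geq-2\log\|\phi^{-\sigma}g_1^{-1}w\|-2\log\|\phi^{-\tau}g_2^{-1}w^*\|-O(1).$$
By the usual estimate for convergents, the second coordinates of $g_1^{-1}f_k$ and $g_1^{-1}e_k$ are $O(e^{-q_k/2})$ and $O(e^{-s_{k+1}/2})$. That of $g_2^{-1}f_k^*$ is $O(1/T_k)=O(e^{(q_k-s_{k+1})/2})$. Put $u=\sigma+\tau$ and $v=\sigma-\tau$, with $\tau\geq0$. The vectors $f_k$ and $e_k$ give
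\begin{align*}
h(\GA ga(\sigma,\tau))&\geq\min(u-s_k,\ s_{k+1}-u,\ q_k-v,\ v+s_{k+1}-s_k-q_k)-O(1),\\
h(\GA ga(\sigma,\tau))&\geq\min(s_{k+1}-u,\ v-q_k)-O(1).
\end{align*}
In the cone we have $v\geq-\frac{1-\ep}{1+\ep}u$. If $u\leq s_{k+1}$, it follows that
$$v+s_{k+1}-s_k-q_k\geq2(\kappa/\lambda-1)\mu^k-O(k).$$
Thus, in the part $s_k\leq u\leq s_{k+1}$ of the cone,
$$h(\GA ga(\sigma,\tau))\geq\min(u-s_k,\ s_{k+1}-u,\ |v-q_k|,\ k)-O(1).$$
Consequently, for every $h_1$ there is $L$ such that the height exceeds $h_1$ somewhere on each sufficiently distant square of side $L$ in the cone.

Suppose that $\GA gA_\ep$ is dense. Then so is $\GA gaA_\ep$ for every $a\in A_\ep$. These sets come arbitrarily close to a fixed compact $A$-orbit, and such orbits exist \cite[Theorem 1.3 and \S2]{Ferte}. The height is then bounded by a fixed constant on arbitrarily large and distant squares of the cone. This is a contradiction, so $\xi\in E(\ep)$.

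\smallskip\noindent\underline{Step 3: the dimension.} Choose the $b_k$ independently and uniformly, and consider the law of $\xi$. Put
$$\theta=\frac{\mu-\kappa}{\mu(\mu-1)}.$$
Prescribing $b_{k_0},\dots,b_k$ has probability $\exp(-\theta\mu^{k+1}+O(k^2))$. For a suitable constant $C$, two different prescriptions give values of $\xi$ at distance at least
$$\rho_k=\exp(-2\mu^k+\kappa\mu^{k-1}-Ck).$$
Let $\rho_{k+1}\leq\rho<\rho_k$. An interval of length $\rho$ is compatible with at most one prescription up to $k$, and with at most $2\rho/\rho_{k+1}$ values of $b_{k+1}$. Its measure is therefore at most
$$e^{-\theta\mu^{k+1}+O(k^2)}\min\big(1,\rho e^{\mu^{k+1}}\big)\leq\rho^\theta e^{O(k^2)}=\rho^{\theta-o(1)}.$$
So $E(\ep)$ has Hausdorff dimension at least $\theta$. For $\mu=\lambda+\sqrt{\lambda^2-\lambda}$ and $\kappa\to\lambda$, this tends to $d(\ep)$.

The intervals of length $\rho_k/2$ show that the upper local dimension of the law is everywhere at least $\theta\mu^2/(2\mu-\kappa)$. This is a lower bound for the packing dimension, and it tends to $1/2$ as $\mu\to\infty$.
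\end{proof}

\section{Bounded orbits}

To prove theorem \ref{bounded}, we assemble flats from finitely many tiles by a substitution. Substitutions underlie the counterexamples to the $t$-adic Littlewood conjecture in positive characteristic \cite{ANL,LS}, which suggested this approach. Our matching rules are a signed form of the equations of Schramm's orthogonal circle patterns \cite{Schramm}. The unit $t$ plays the part of the spectral parameter of discrete integrable geometry \cite{BP}.

Let $\Theta\subset\RR/180\dg\ZZ$ be the set of the six odd multiples of $15\dg$. A vertex of $\ZZ^2$ is {\it even} or {\it odd} according to the sum of its coordinates. A unit square with label $\alpha\in\Theta$ carries the {\it angles} $\alpha$ and $90\dg-\alpha$ at its lower and upper even corners. It carries the {\it ratios} $\cot\alpha$ and $\tan\alpha$ at its lower and upper odd corners.

\begin{definition} A {\it pattern} is a labelling of all the unit squares such that:
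\begin{itemize}
\item[(P1)] the angles around an even vertex satisfy $\theta_{NE}+\theta_{SW}=\theta_{NW}+\theta_{SE}$;
\item[(P2)] the ratios around an odd vertex satisfy $r_{NE}\,r_{SW}=r_{NW}\,r_{SE}$;
\item[(P3)] two squares with a common edge have different angles at its even end, or equivalently different ratios at its odd end.
\end{itemize}
\end{definition}

The patterns form a compact space $\Omega$, on which the even translations act. It contains the checkerboard with labels $45\dg$ and $135\dg$.

\begin{proposition}\label{patterns} The space $\Omega$ contains a continuum of pairwise disjoint non-empty closed invariant subsets.
\end{proposition}

\begin{proof} Let $\delta=\pm60\dg$ and let $P$ be a pattern. Dilate $P$ by $3$. Replace each square of label $\theta$ whose south-west corner is even by the block
$$\begin{array}{|c|c|c|}\hline
90\dg-\theta&\delta-\theta&\theta-\delta\\\hline
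\theta+\delta+90\dg&3\theta+90\dg&\theta-\delta+90\dg\\\hline
\theta+\delta&-\theta-\delta&90\dg-\theta\\\hline
\end{array}$$
For the other squares, use the left-right mirror image of this block. We check that the result $S_\delta(P)$ is a pattern.

Inside a block, (P1) reduces to $3\delta=0$, and (P2) reduces to the identity
$$\tan(\theta-\delta)\tan\theta\tan(\theta+\delta)=-\tan3\theta.$$
For (P3), we need $\alpha-\alpha'\neq0$ for neighbors in a row and $\alpha+\alpha'-90\dg\neq0$ for neighbors in a column. All these quantities are odd multiples of $30\dg$.

Now follow any side of a block, starting from its even end, where the old square had angle $\psi$. The three small squares have, on this side, the angles
$$\psi+\delta,\qquad-\psi-\delta,\qquad90\dg-\psi.$$
These are injective functions of $\psi$, which gives (P3) across the side. At the two new vertices of the side, the quotient of the ratios is $-1$ and the difference of the angles is $90\dg+\delta$. These values are the same for both adjacent blocks, which gives (P1) and (P2) there. At an old vertex, all four angles are increased by $\delta$, or all four ratios are inverted. So $S_\delta(P)$ is a pattern.

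For a sequence $\boldsymbol\delta=(\delta_n)$, let $\Omega_{\boldsymbol\delta}$ be the set of patterns which, for every $n$, are even translates of an element of $S_{\delta_1}\cdots S_{\delta_n}(\Omega)$. It is a decreasing intersection of non-empty compact invariant sets.

It remains to see that a pattern of $\Omega_{\boldsymbol\delta}$ determines $\boldsymbol\delta$. Consider $S_\delta(P)$, where $P$ is itself obtained by substitution. The centers of the blocks have labels $45\dg$ modulo $90\dg$. No other class of squares modulo $3\ZZ^2$ has this property. Indeed, the other entries of a block have the form $\pm\theta+\text{constant}$, and $P$ contains two squares with even south-west corner whose labels differ by $120\dg$. The blocks can thus be recognized. The two lower corner labels of a block add up to $90\dg+\delta$. This determines $\delta$, and then $P$ up to an even translation. We conclude by induction.
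\end{proof}

We now attach matrices to a pattern. Let $z\neq0$ be a real parameter, and put
$$\rho(\theta)=\begin{pmatrix}\cos\theta&-\sin\theta\\\sin\theta&\cos\theta\end{pmatrix},\qquad m(r)=\begin{pmatrix}rz&r+z\\0&1\end{pmatrix},\qquad J=\begin{pmatrix}-z&-1\\-1&z\end{pmatrix}.$$
Direct multiplication gives, in $\PGL(2,\RR)$,
\begin{gather}
m(\cot\alpha)\,\rho(\alpha-90\dg)\,m(\tan\alpha)=\rho(\alpha),\label{tile}\\
m(\cot\alpha)\,\rho(\alpha-90\dg)=\rho(90\dg)\big(z+\rho(2\alpha-90\dg)+J\big).\label{step}
\end{gather}
On $\dH$, the map $m(r)m(r')^{-1}$ is the homothety of center $z$ and ratio $r/r'$. The map $m(r)^{-1}m(r')$ is the homothety of center $-1/z$ and ratio $r'/r$.

Assign to each edge $e$ of $\ZZ^2$ an element $g_e(z)$ of $\PGL(2,\RR)$, as follows. The edge east of the origin gets the identity. If a horizontal edge $e$ and a vertical edge $e'$ form a corner, we require $g_{e'}=g_e\rho(\theta)$ if this corner has angle $\theta$, and $g_{e'}=g_em(r)$ if it has ratio $r$. These conditions are consistent around each vertex by (P1) and (P2), and around each square by \eqref{tile}. So they define the $g_e(z)$ uniquely.

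Let $t$ be as in theorem \ref{bounded} and let $\OO$ be the ring of integers of $\KK$. Let $\omega=\rho(120\dg)$, a cube root of unity. Condition \eqref{norm} says that $1+t^2$ is a norm from $\KK(\omega)$. It is preserved by $t\mapsto1/t$. It is also preserved by $t\mapsto t^3$, because $1+t^6=(1+t^2)(t^2+\omega)(t^2+\bar\omega)$. So we may assume that $|t|$ is as large as we like, and that $t\equiv1$ modulo each prime above $2$. Then $(1+t)^2$ and $1+t^2$ belong to $2\OO$.

\begin{lemma}\label{integral} There is a lattice $\widetilde\GA$ of $\widetilde G$, commensurable with a conjugate of $\PSL(2,\OO)$, which contains $(g_e(t),g_e(t^*))$ for every pattern and every horizontal edge $e$.
\end{lemma}

\begin{proof} We have $J^2=1+z^2$ and $J\omega=\bar\omega J$. The values $z=t$ and $z=t^*$ thus give the two real embeddings of the quaternion algebra $(-3,1+t^2)$ over $\KK$. This algebra is split by \eqref{norm}. Let $\mathfrak a=(2,1+t)$, so that $\mathfrak a^2\subseteq2\OO$. Put
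$$\Lambda=\OO[\omega]+\tfrac12\mathfrak a\,\OO[\omega]J,\qquad\Pi=\mathfrak a\,\OO[\omega]+\OO[\omega]J.$$
Then $\Lambda$ is an order containing $J$, and we have $\Lambda\Pi\subseteq\Pi$ and $\Pi^2\subseteq2\Lambda$. Let $\widetilde\GA$ be the normalizer of $\Lambda$ modulo $\KK^\times$. It contains the image of $\Lambda^\times$ with finite index \cite{Vigneras}, which gives the commensurability.

One passes between horizontal edges by powers of $\rho(30\dg)$ and by the elements \eqref{step}. The matrix $\rho(30\dg)$ is proportional to $1-\bar\omega$, which normalizes $\Lambda$. In \eqref{step}, $\beta=\rho(2\alpha-90\dg)$ is a sixth root of unity, and $x=t+\beta+J$ has reduced norm $(\beta+\bar\beta)t$. If $\beta\neq\pm1$, then $x$ is a unit of $\Lambda$. If $\beta=\pm1$, then $x$ and $\bar x$ lie in $\Pi$ and $x\bar x=\pm2t$. Hence $x\Lambda x^{-1}$ and $x^{-1}\Lambda x$ lie in $\frac12\Pi^2\subseteq\Lambda$.
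\end{proof}

We identify $G/A$ with the space of pairs of oriented geodesics of $\HH$, on which $\widetilde G$ acts. For $v\in2\ZZ^2$, let $\ga_v\in\widetilde\GA$ be the element attached to the edge east of $v$. Let $P_v$ be the pattern $P$ with its origin moved to $v$.

\begin{lemma}\label{flat} For large $|t|$, there are a continuous injection $\Psi:\Omega\to G/A$ and a compact subset $Q$ of $\widetilde G$ such that, for every pattern $P$:\\
\indent 1) $\Psi(P)=\ga_v\Psi(P_v)$ for all $v\in2\ZZ^2$,\\
\indent 2) every $g\in G$ with $gA=\Psi(P)$ belongs to some $\ga_vQ$.
\end{lemma}

\begin{proof} Implied constants do not depend on $t$ or $P$. Write $\ga_v(i,i)=(p_v,p'_v)$. The matrices of the four edges at an even vertex differ by rotations fixing $i$.

Consider the first factor, where $z=t$. Crossing an odd vertex horizontally multiplies $g_e$ by a homothety $\chi$ of center $t$. Its ratio lies in a fixed finite set, and differs from $1$ by (P3). The points $\chi^{\pm1}(i)$ are at distance $2\log|t|+O(1)$ from $i$. As $|t|\to\infty$, their directions seen from $i$ tend to that of $\infty$. Crossing an even vertex multiplies $g_e$ by a rotation about $i$, whose geometric angle is at least $60\dg$ by (P3).

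The points $p_v$ of a row therefore form a broken geodesic with long sides and with angles at least $50\dg$. Such a path stays within $O(1)$ of a geodesic, and advances along it by $2\log|t|+O(1)$ at each step. Vertical steps use homotheties of center $-1/t$, so they move $p_v$ by $O(1)$. Hence all rows follow the same oriented geodesic. In the second factor $z=t^*=\pm1/t$, and rows and columns exchange their roles. Let $\Psi(P)$ be the resulting pair of geodesics. Continuity and 1) are clear.

Let $c(v)\in\RR^2$ be the coordinates of the projection of $(p_v,p'_v)$ to this flat. A step in $2\ZZ^2$ changes the corresponding coordinate by $\pm2\log|t|+O(1)$, and the other by $O(1)$. Given a point of $\RR^2$, choose $v$ which minimizes, up to $1$, the $\ell^1$-distance from $c(v)$ to this point. This distance is $O(\log|t|)$, since otherwise one step would decrease it by more than $1$. This proves 2).

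For injectivity, note that each of the four half-axes gives a word in rotations and homotheties. Suppose that two patterns give different words on a half-axis. Join the two tails at the first different letter. The quotient of these two letters is a rotation of angle at least $60\dg$, or a homothety of the type above. So we obtain a broken geodesic of the same kind, and its two ends are distinct. Hence $\Psi(P)$ determines the four words. These determine the labels of the squares along the axes, and (P1) and (P2) then determine all the others.
\end{proof}

\begin{proof}[Proof of theorem \ref{bounded}] After conjugation, $\GA$ is commensurable with $\widetilde\GA$. So $\GA\widetilde\GA$ is a finite union of cosets $\GA\kappa_p$. With the sets $\Omega_{\boldsymbol\delta}$ of proposition \ref{patterns}, put
$$Z_{\boldsymbol\delta}=\{\GA g:gA\in\GA\widetilde\GA\,\Psi(\Omega_{\boldsymbol\delta})\}.$$
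This set is $A$-invariant. By lemma \ref{flat}, it is the image of the compact set
$$\bigcup_p\{g\in G\cap\kappa_pQ:gA\in\kappa_p\Psi(\Omega_{\boldsymbol\delta})\}.$$
So all the $Z_{\boldsymbol\delta}$ lie in one compact subset of $X$, and each contains a minimal set. Since $\Psi$ is injective and $\GA\widetilde\GA$ is countable, a point of $X$ belongs to at most countably many $Z_{\boldsymbol\delta}$. We therefore obtain a continuum of distinct minimal sets. Only countably many of them are orbits, because a compact orbit comes from the axes of an element of $\GA$ \cite[Theorem 1.3]{Ferte}.

It remains to check the examples. In $\QQ(\sqrt3)$, every unit satisfies \eqref{norm}. For $t=(1+\sqrt2)^2$ we have $1+t^2=3(2+\sqrt2)^2$. For $t=\varphi^2$, where $\varphi=(1+\sqrt5)/2$, we have $1+t^2=3\varphi^2$. Since $1+t^2=(1-t)^2+2t$, condition \eqref{norm} also holds whenever $6t$ is a square in $\KK$. This covers the squares of the units of $\QQ(\sqrt6)$.

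Finally, let $q\equiv5\pmod{24}$ be prime, and let $t=x+y\sqrt{3q}>1$ be the fundamental unit of $\QQ(\sqrt{3q})$. Here $x,y\in\ZZ$ and the norm of $t$ is $1$, so $(1+t)^2=(2x+2)t$. Write $2x+2=nu^2$ and $2x-2=n'v^2$ with $n,n'$ squarefree. Then $nu^2-n'v^2=4$, and $nn'$ is $3q$ or $12q$. As $t$ is not a square, $\{n,n'\}$ is $\{3,q\}$, $\{2,6q\}$ or $\{6,2q\}$. The first two cases are impossible, because $\pm2$ and $\pm3$ are not squares modulo $q$. In the last case $6t$ is a square in $\KK$.
\end{proof}

\end{document}
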